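\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,enumerate,geometry,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\e}{\varepsilon}
\newcommand{\bbC}{\mathbb C}
\newcommand{\bbD}{\mathbb D}
\newcommand{\bbE}{\mathbb E}
\newcommand{\bbP}{\mathbb P}
\newcommand{\bbR}{\mathbb R}
\newcommand{\bbT}{\mathbb T}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cN}{\mathcal N}
\newcommand{\cF}{\mathcal F}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\newcommand{\db}{\bar\partial}
\newcommand{\wt}{\widetilde}
\newcommand{\wh}{\widehat}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\ex}{ex}

\title{The optimal rate of convergence of tree-weighted planar maps to Liouville quantum gravity under circle packing and Riemann uniformization}
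\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Holden and Yu showed that spanning tree weighted planar maps converge to $\sqrt2$-Liouville quantum gravity under circle packing and Riemann uniformization. We determine the rate in the sphere and whole-plane topologies. With $n$ triangles per unit quantum area, the uniform distance between the embedded exploration path and $\mathrm{SLE}_8$ is $n^{-(3-2\sqrt2)+o(1)}$, and so is the diameter of the largest circle or face. This holds under every strong coupling of the encoding walk with Brownian motion, and no coupling gives a better exponent.
\end{abstract}

\section{Introduction}

A planar map is a connected graph drawn in the sphere without crossings. Large random planar maps are discrete random surfaces, and for many natural laws they are expected to approximate the surfaces of Liouville quantum gravity (LQG). Limit theorems of three kinds support this picture.
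\begin{enumerate}
\item The walk encoding a decorated map converges to the Brownian motion encoding an SLE-decorated LQG surface \cite{She,DMS}.
\item The graph metric converges. See \cite{LG,Mie} for uniform maps and the preprint \cite{OAI} for FK and tree-weighted maps.
\item The map converges once it is drawn by a discrete conformal embedding. Examples are the Tutte embedding of mated-CRT maps \cite{GMS} and of tree-weighted maps \cite{Hol}, the Cardy embedding of uniform triangulations \cite{HS}, and the circle packing of uniform simple triangulations \cite{HWWM}. Holden and Yu \cite{HY} treat the circle packing and the Riemann uniformization of tree-weighted maps.
\end{enumerate}

The proof in \cite{HY} rests on ergodicity and gives no rate, and we know of no earlier rate for these maps. In this paper we find the exact exponent. It is the H\"older exponent of $\mathrm{SLE}_8$ parameterized by quantum area. Thus, up to a factor $n^{o(1)}$, the embedded map is as close to its limit as the discreteness of time allows.

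\subsection{Background and context}

\subsubsection{Tree-weighted maps and their embeddings}

Under the Mullin bijection, a nearest-neighbor walk in $\mathbb Z^2$ encodes a planar map $M$ with a spanning tree. It also encodes a triangulation $T$, with one triangle for each step, whose vertices are the vertices and the faces of $M$; see \cite[Section 2.3]{HY}. We consider two settings.
\begin{itemize}
\item \emph{Whole-plane topology.} The walk $\cZ^n$ is a two-sided simple random walk, and $\bbT=\bbR$.
\item \emph{Sphere topology.} Here $n$ is even, $\cZ^n$ is a uniform $n$-step walk from $0$ to $0$ in the closed first quadrant, and $\bbT=(0,1]$. Then $M$ has $n/2$ edges and is weighted by its number of spanning trees.
\end{itemize}

The embeddings are those of \cite{HY}. Each assigns a set $\Phi(k)\subset\wh\bbC$ to the $k$th step.

For the \emph{circle packing}, every multiple edge of $T$ is collapsed to a single edge, together with what it encloses (on the sphere, the largest complementary component is kept). The resulting simple triangulation is packed. The set $\Phi(k)$ consists of the three disks of the $k$th triangle and the interstice between them. If this triangle was collapsed onto an edge, $\Phi(k)$ consists of the two disks of that edge.

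For the \emph{Riemann uniformization}, faces of $M$ of degree one or two are collapsed, the other faces are made into regular polygons of unit side, and the resulting surface is mapped conformally into $\wh\bbC$. The set $\Phi(k)$ is the image of the one or two closed faces of $M$ that are vertices of the $k$th triangle.

Both embeddings may be composed with M\"obius transformations.

\subsubsection{Liouville quantum gravity and strong couplings}

Throughout, $\gamma=\sqrt2$ and $Q=2/\gamma+\gamma/2$, so that $\gamma Q=3$. Let $Z=(Z^1,Z^2)$ be a Brownian motion whose coordinates are independent with variance $t/2$. In the whole-plane topology $Z$ is two-sided, and encodes a $\gamma$-quantum cone with an independent space-filling $\mathrm{SLE}_8$ \cite{DMS}. In the sphere topology $Z$ is a quadrant excursion of duration one, and encodes a unit area quantum sphere with such a curve \cite{MSs}. We write $h$ for the field, $\mu$ for the area measure, and $\eta$ for the curve, which runs from $\infty$ to $\infty$ and is parameterized by $\mu$.

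For a coupling of $Z$ with the linearly interpolated walks $\cZ^n$, let
\[
\cK_n=\big\{|\cZ^n_t-\sqrt n\,Z_{t/n}|\le\log^2(n+|t|)\text{ for all }t\in n\bbT\big\}.
\]
This is the closeness provided by a strong coupling in the sense of Koml\'os, Major and Tusn\'ady \cite{KMT}. Gwynne, Holden and Sun \cite{GHS} used such couplings to compare graph distances in planar maps.

\subsection{Main results}

Let $d_{\rm sp}$ be the spherical metric. Set
\[
\alpha=\frac{2}{(2+\gamma)^2}=3-2\sqrt2=0.1715\ldots,\qquad
\Delta_n=\sup_{t\in\bbT}\ \sup_{x\in\Phi(\lceil nt\rceil)}d_{\rm sp}(x,\eta(t)).
\]
Let $\mathrm{mesh}_n$ be the supremum of the spherical diameters of the disks of the packing, or of the faces of the uniformized map.

\begin{theorem}\label{thm:main}
Consider either topology, either embedding, and any coupling of $Z$ with $(\cZ^n)_n$. Almost surely the embeddings can be normalized so that, for every $\e>0$ and all large $n$ for which $\cK_n$ occurs, the following hold.
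\begin{enumerate}
\item $\Delta_n\le n^{-\alpha+\e}$.
\item $n^{-\alpha-\e}\le\mathrm{mesh}_n\le n^{-\alpha+\e}$.
\item Fix a bounded interval $J\subset\bbT$. Give mass $2/n$ to each embedded vertex of $T$, or mass $4/n$ to each embedded vertex of $M$, that corresponds to a downward step in $nJ$. This measure is within Prokhorov distance $n^{-\alpha+\e}$ of $\mu|_{\eta(J)}$.
\end{enumerate}
Conversely, almost surely $\Delta_n\ge n^{-\alpha-\e}$ for all large $n$ and all normalizations, whether or not $\cK_n$ occurs.
\end{theorem}

\begin{theorem}\label{thm:rate}
There is a coupling under which, for both embeddings,
\[
\frac{\log\Delta_n}{\log n}\to-(3-2\sqrt2),\qquad \frac{\log\mathrm{mesh}_n}{\log n}\to-(3-2\sqrt2).
\]
The convergence is almost sure in the whole-plane topology and in probability in the sphere topology.
\end{theorem}

These results sharpen \cite[Theorems 1.3, 1.4, 1.6 and 1.7]{HY}. On the sphere one may normalize by sending points of $\Phi(1)$, $\Phi(\lceil n/4\rceil)$ and $\Phi(n/2)$ to $\infty$, $1$ and $0$, with $\eta$ normalized likewise. Indeed, this changes the embedding by a M\"obius map within $O(\Delta_n)$ of the identity. The exponent of the mesh is then a statement about the random map alone.

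We do not treat the disk topology, which would need a separate analysis of the boundary layer. We also do not claim that the exponent in assertion 3 is optimal.

\subsection{Proof outline}

The errors of the embedding should cancel because the small-scale geometry is isotropic. To use isotropy we need the walk to be a local function of the quantum surface, and a strong coupling does not provide this.

We therefore first study \emph{local perturbations} of $Z$, obtained by resampling it on time blocks of length about $m$, either as a Brownian path or as a walk. In Section~\ref{sec:local} we show that on a ball containing $N$ steps, such a perturbation changes the conformal structure by a relative error of roughly
\begin{equation}\label{eq:heur}
m^{-1/2}+(N/m)^{-\beta},\qquad \beta=\tfrac14(\sqrt{17}-3)=0.2807\ldots
\end{equation}
The bound survives arbitrary changes on a random fraction $m^{-1/2}$ of the blocks. The qualitative theorem of \cite{HY} starts an induction over scales, and rotation invariance improves the error at each step. This follows the general scheme of quantitative homogenization \cite{AKM}. For qualitative homogenization of Beltrami equations and circle packings, see \cite{ARST,IM}. The deterministic estimates we need are in Section~\ref{sec:det}. They require no bound on the degrees.

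In Section~\ref{sec:rate} we show that a typical Brownian path and any typical walk close to it are joined by two local perturbations, each followed by a sparse change. Since $m$ plays no role in the original coupling, we may choose it separately for each ball. We take $m=N^{2\alpha}$. Then \eqref{eq:heur} is $O(N^{-\alpha})$, because
\begin{equation}\label{eq:num}
\beta(1-2\alpha)=0.1844\ldots>\alpha .
\end{equation}
A multifractal estimate and the Cauchy formula then give the theorems.

\medskip
\noindent\textbf{Notation.} We write
\[
\ell=\log n,\qquad \Lambda=e^{\ell^{0.6}},\qquad L=e^{\ell^{0.7}},\qquad H=e^{\ell^{0.95}} .
\]
The block length $m$ lies between a fixed positive power of $n$ and $n$, and
\[
q=m^{-1/2}\ell^8,\qquad w=m^{1/2}\ell^3 .
\]
An event holds \emph{with overwhelming probability} (w.o.p.) if it fails with probability $O(n^{-a})$ for every $a$, uniformly in the parameters. Constants $c,C$ may change from line to line. A square $S$ has center $c_S$ and side $|S|$. Dilates of balls and squares are concentric. We write $\cC$ for the Cauchy transform, and use the $L^p$ theory of $\cC$ and of the Beurling transform $\partial\cC$ as in \cite{AIM}.

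\section{Preliminaries}

\subsection{Two qualitative results}

\begin{theorem}[{\cite[Theorems 1.4 and 1.7]{HY}}]\label{thm:HY}
In the whole-plane topology, for either embedding, there are a coupling and normalizations in $\bbC$ such that $n^{-1/2}\cZ^n_{nt}\to Z_t$ and $\sup_{x\in\Phi(\lceil nt\rceil)}|x-\eta(t)|\to0$ in probability, locally uniformly in $t$.
\end{theorem}

The normalized curve $\eta$ is a measurable function of $Z$. By Lusin's theorem, two Brownian motions that are close in probability therefore encode curves that are close in probability. By gluing couplings along the walk, the second convergence in Theorem~\ref{thm:HY} holds under \emph{every} coupling for which the first one does.

The next result extends a theorem of He and Schramm \cite{HeS}.

\begin{theorem}[{\cite[Theorem 4.3]{HY}}]\label{thm:HeS}
Let $P_j,P_j'$ be oriented circle packings in $\bbC$ of the same disk triangulation, with additional tangencies between boundary disks allowed. Let $f_j$ be a homeomorphism between their carriers which matches corresponding disks and fixes $0$ and $1$. Suppose the carriers of $P_j$ exhaust $\bbC$, and the spherical diameters of its disks and bounded interstices tend to zero. Then $f_j$ tends to the identity uniformly in the spherical metric.
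\end{theorem}

\subsection{Liouville quantum gravity and mating of trees}

Until Section~\ref{sec:global}, $Z$ is a two-sided Brownian motion and one step of a walk corresponds to one unit of quantum area. Fix a large constant $A$. By scale invariance we may embed the quantum cone so that $\eta(0)=0$ and
\begin{equation}\label{eq:window}
h|_\bbD=h^0-\gamma\log|\cdot|+\gamma^{-1}\log n^A,
\end{equation}
where $h^0$ is a whole-plane Gaussian free field (GFF) with mean zero on $\partial\bbD$. For a path $X$, $j\in\{1,2\}$ and $s\le t$, put
\[
d^j_X(s,t)=d^j_X(t,s)=X^j_s+X^j_t-2\min_{[s,t]}X^j .
\]
We use the following standard facts \cite{DMS,MS4}.
\begin{enumerate}[(M1)]
\item We have $\eta(s)=\eta(t)$ exactly when $s,t$ are linked by a chain of bounded length in which consecutive times have $d_Z^1=0$ or $d_Z^2=0$. Up to a fixed factor, $d^j_Z(s,t)$ is the quantum length of the path from $\eta(s)$ to $\eta(t)$ in the $j$th tree. This path is the image of the times $u$ at which $Z^j$ is minimal on $[s,u]$ or on $[u,t]$. The two tree paths bound $\eta([s,t])$.
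\item The trees consist of flow lines of a GFF $h^{\rm IG}$, independent of $h$ and defined modulo $2\pi\chi$, where $\chi=1/\sqrt2$. Until it leaves an open set, a flow line and its quantum length are determined by the two fields in that set. The order in which $\eta$ visits two points is given by the sides on which their flow lines merge. A rotation acts on $h^{\rm IG}$ by composition and addition of a constant.
\item For an interval $I$ independent of $Z$, the curve-decorated surface $\eta(I)$ is a function of the increments of $Z$ on $I$ \cite[Lemma 2.17]{AG}. Its boundary consists of $\mathrm{SLE}_2$-type curves, which are locally conformally removable \cite{JS,RS}.
\end{enumerate}

\subsubsection{Quantitative bounds on SLE and LQG}

Let $h_r(z)$ denote the circle average, and put
\[
\cN(z,r)=m^{-1}r^3e^{\gamma h_r(z)},\qquad \cN(S)=\cN(c_S,|S|).
\]
This is the typical number of blocks in $B(z,r)$. The ball $B(z,r)$ is \emph{admissible} if $B(z,\ell^2r)\subset\frac12\bbD\setminus\{0\}$ and $r\ge n^{-A'}$, where $A'$ is an arbitrary constant. By the usual moment bounds for $\mu$ \cite{RV}, for large $A'$,
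\begin{equation}\label{eq:tiny}
\bbP\big[\mu(B(z,n^{-A'}))\le1\text{ for all }z\in\tfrac12\bbD\big]\ge1-n^{-cA'} .
\end{equation}
Since $A'$ is arbitrary, we may assume this event when proving that something holds w.o.p.

Uniform statements about paths refer to times $|t|\le e^{\ell^{1.5}}$. W.o.p.\ all times within $d_Z^j$-distance $n$ of $\eta^{-1}(\bbD)$ lie well inside this range, by \cite[Lemma 2.12]{HY}.

Let $\cF_{z,r}$ be generated by the two fields outside $B(z,r)$. Given $\cF_{z,r}$, each field in the ball is a zero-boundary GFF plus its \emph{harmonic part}.

\begin{lemma}\label{lem:basic}
W.o.p.\ the following hold for all admissible balls.
\begin{enumerate}[(i)]
\item The harmonic parts for $B(z,r)$ oscillate by at most $\ell^{0.55}$ on $B(z,r/2)$, and
\[
|\log \cN(z,r)-\log \cN(z',r')|\le\ell^{0.55}\Big(1+\log\frac{r+r'+|z-z'|}{r\wedge r'}\Big)^{1/2}.
\]
\item For fixed $C\ge3$, the least mass of a ball of radius $r\ell^{-C}$ in $B(z,r)$ lies between $\Lambda^{-1}m\cN(z,r)$ and $\Lambda m\cN(z,r)$.
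\item Every segment of $\eta$ in $\bbD$ of diameter $d\ge n^{-A'}$ contains a ball of radius $d\ell^{-3}$.
\item For $s<t$ and $1\le v\le n$, the set of $u\in[s,t]$ with $Z^j_u\le\min_{[s,t]}Z^j+v$ is covered by $\ell^2$ intervals of length $v^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (i) follows from Gaussian concentration and a union bound over a net.

For (ii), the logarithm of the mass of a half-ball for the zero-boundary GFF has a Gaussian lower tail \cite[Lemma 4.5]{DS}. With (i) this gives the lower bound. For the upper bound take $\ell^2$ disjoint balls of radius $2r\ell^{-C}$. Given the field outside them, the masses of their halves are independent, with means at most $\Lambda m\cN(z,r)/2$. Apply Markov's inequality to each.

For (iii), the first part of the segment contains a point of a fixed grid of polynomially small mesh \cite[Proposition 3.4 and Remark 3.9]{GHM}. Started from a given point and run to distance $\rho$, the curve fails to fill a ball of radius $\theta\rho$ with probability at most $Ce^{-c/\theta}$ \cite[Lemma 3.6]{GHM}. Take a union bound.

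For (iv), fix an integer starting time and an integer level $x$. After each visit below $x+v+1$, the process $Z^j$ has probability at least $c$ of dropping below $x$ within time $v^2$. So $\ell^2/2$ successive failures have probability at most $e^{-c\ell^2}$, and a union bound finishes the proof.
\end{proof}

We use (i) constantly in the following form. Changing the radius by a power of $\ell$ changes $\cN$ by a factor at most $\Lambda$. Changing it by a power of $L$ changes $\cN$ by a factor $H^{o(1)}$. The same applies to moving the center by a corresponding multiple of the radius.

Call $B(z,r)$ \emph{fine} if $|\eta(s)-\eta(t)|\le r/\Lambda$ whenever $\eta(s)\in B(z,2r)$ and $d_Z^j(s,t)\le\ell w$ for some $j$. W.o.p.\ this covers all pairs with $|s-t|\le10m\ell^2$.

\begin{lemma}\label{lem:fine}
W.o.p., if $B(z,r)$ is admissible and $\cN(z,r)\ge H^{1/2}$, then $B(z,\lambda r)$ is fine for $1\le\lambda\le\ell$.
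\end{lemma}

\begin{proof}
By (M1) and Lemma~\ref{lem:basic}(iv), the tree path from $\eta(s)$ to $\eta(t)$ is covered by $O(\ell^2)$ segments of mass $\ell^2w^2$. If its diameter exceeds $r/\Lambda$, one of them contains a ball of radius $r/\Lambda^2$ near $\eta(s)$. Such a ball has mass at least $mH^{1/3}$, a contradiction.
\end{proof}

\begin{lemma}\label{lem:rot}
Let $B(z,t)$ be admissible and $r\le t\ell^{-2}$. Suppose the harmonic parts oscillate by at most $\ell$ on $B(z,t/2)$. Given $\cF_{z,t}$, the law of $(h,h^{\rm IG})|_{B(z,100r)}$ has a density $\rho$ with respect to a law $\bbP_0$ invariant under rotations about $z$, and
\[
\bbE_0[(\rho-1)^2/\rho]\le C(\ell r/t)^2 .
\]
If $r\le t\ell^{-5}$, then $1/2\le\rho\le2$ w.o.p.
\end{lemma}

\begin{proof}
A Cameron--Martin shift of norm $O(\ell r/t)$ makes the harmonic parts constant on $B(z,200r)$. After this shift the law of $h$ is rotation invariant there. So is the law of $h^{\rm IG}$ minus its average on $\partial B(z,200r)$. That average is an independent Gaussian of variance $\sigma^2=\log(t/200r)$. Modulo $2\pi\chi$, its density with respect to the uniform law is $1+O(e^{-\sigma^2/2\chi^2})=1+O(r/t)$. Replacing it by a uniform variable gives $\bbP_0$. The estimates follow from the Cameron--Martin formula.
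\end{proof}

\subsection{Charts}\label{sec:charts}

Let $X$ be a second path which stays within distance $w$ of a translate of $Z$. It is either a lattice walk or a \emph{Brownian path}, meaning a path that encodes a surface as in (M1) and (M3). Divide time into \emph{blocks} of length at most $m\ell^2$, and let $B=B(z,r)$ be fine. We attach to $X$ a surface $\Sigma$, and to each block a compact subset of $\Sigma$ called its \emph{tile}.
\begin{itemize}
\item For a Brownian path, $\Sigma$ is the encoded surface. The tile is the part traced during the block.
\item For Riemann uniformization, $\Sigma$ is the surface made of polygons. The tile consists of the polygons belonging to the steps that meet the block.
\item For circle packing, recall that double edges of $T$ correspond to \emph{cone excursions}, that is, intervals $[a,b]$ with $d_X^1(a,b)=d_X^2(a,b)=0$. Collapse those with an endpoint in $\eta^{-1}(2B)$. For these, $\eta([a,b])$ has diameter $O(r/\Lambda)$ by (M1). Let $\Sigma$ be the resulting triangulated surface. The tile consists of the triangles, possibly collapsed, of the steps that meet the block.
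\end{itemize}
The tile of a block $I$ lies \emph{over} the points of $\eta(I)$. Let $\Sigma_V$ be the union of the tiles lying over some point of $V$. Triangles sharing a vertex have times with $d_X^1\wedge d_X^2\le2$, and $|d_X^j-d_Z^j|\le4w$. Hence, in all three cases:
\begin{equation}\label{eq:adj}
\text{if a tile over $B$ meets another tile, the points under them are within distance $Cr/\Lambda$.}
\end{equation}

\begin{definition}
A \emph{chart} of $X$ over $B$ is an embedding $f$ into $\bbC$ of a neighborhood of $\Sigma_B$ which is conformal or, in the third case, is the straight-line drawing of an oriented circle packing. We identify it with the set-valued function $F(x)=f(\Sigma_{\{x\}})$. Inequalities for $F(x)$ apply to all its values, and in linear expressions we use any Borel selection.

The chart is \emph{$\delta$-flat} at $(y,t)$ if there are $a\ne0$ and $b$ with
\[
|F(x)-b-a(x-y)|\le\delta|a|t\qquad\text{for }x\in B(y,1000t).
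\]
We call $a$ the \emph{slope}, and call $F$ \emph{normalized} if $a=1$ and $b=y$. For a square, $a_S$ and $b_S$ refer to $(c_S,|S|)$. The \emph{excess} is
\[
\ex_p(F;y,t)=|a|^{-1}t^{-1-2/p}\inf_{G\text{ holomorphic}}\|F-G\|_{L^p(B(y,t))},\qquad p\in\{1,\infty\}.
\]
\end{definition}

Charts exist by the uniformization and circle packing theorems. A chart restricts to a chart over a smaller fine ball, unless that ball lies in a collapsed excursion. This cannot happen if the two balls are linked by a chain of overlapping fine balls with comparable consecutive radii, as they always will be.

Since $f$ is an open map, we have for every compact $V$:
\begin{equation}\label{eq:bdry}
\text{$\partial F(V)$ is covered by the images of tiles over $V$ that meet a tile not over $V$.}
\end{equation}
With \eqref{eq:adj}, this gives a maximum principle for $F$. It also shows that a flat chart maps a ball onto a set containing a ball of nearly the expected size.

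\section{Deterministic estimates for charts}\label{sec:det}

In this section we prove two lemmas. The first says that flatness on most small squares implies flatness on a large ball. The second measures how far the map between two circle packings is from being holomorphic.

\subsection{From small squares to large balls}

The next lemma uses only that $f$ is continuous and injective.

\begin{lemma}\label{lem:flat}
For every $\delta>0$ there is $\delta_1>0$ with the following property. Let $F$ be a chart over $B(0,4/\delta_1)$. Suppose $B(0,2/\delta_1)$ is tiled by finitely many squares of side at most $\delta_1$, each called good or bad, such that:
\begin{enumerate}[(i)]
\item if a tile over $B(c_S,1000|S|)$ meets another tile, the points under them are within $\delta_1|S|$;
\item $F$ is $\delta_1$-flat at every good square;
\item for each bad $S$ meeting $B(0,1/\delta_1)$ there is a Jordan curve of diameter at most $\delta_1$ around $2S$, such that the set $\partial(S)$ of squares whose doubles meet the curve consists of good squares;
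\item $\sum_{S'}\big(\sum_{S:\,S'\in\partial(S)}|S|\big)^2\le\delta_1$.
\end{enumerate}
Then $F$ is $\delta$-flat at $(0,1)$.
\end{lemma}

\begin{proof}
Take a sequence with $\delta_1\to0$, and arrange that $0\in F(0)$ and $\sup_{B(0,1)}|F|=1$. We show that a subsequence converges locally uniformly to a nonconstant affine map.

For good $S$, the disks $U_S=B(b_S,|a_S||S|/8)$ lie in $F(B(c_S,|S|/4))$ by \eqref{eq:bdry}, and are disjoint by (i). Let $v$ be either $F$ or $\min(\log_+|F|,\Theta)$, where $\Theta\ge1$. For bad $S$, \eqref{eq:bdry} gives
\[
\osc_{2S}v\le\sum_{S'\in\partial(S)}\osc_{2S'}v .
\]
For the second choice of $v$ we use that $F$ has no zero inside the curve, unless the curve lies in $B(0,1)$, where $v=0$. By (iv), in any fixed ball,
\begin{equation}\label{eq:badsum}
\sum_{S\text{ bad}}|S|\osc_{2S}v\le\delta_1^{1/2}\Big(\sum_{S\text{ good}}(\osc_{2S}v)^2\Big)^{1/2},
\end{equation}
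where the last sum is taken in a slightly larger ball.

\emph{Boundedness.} Suppose $|F(x)|$ takes a value at least $e^\Theta$, with $1\le|x|\le R$, and take the second $v$. If $v$ is nonconstant on the double of a good square, then $0\notin F(B(c_S,100|S|))$. Hence $U_S\subset\{1/2<|y|<2e^\Theta\}$ and $(\osc_{2S}v)^2\le C\int_{U_S}|y|^{-2}dy$. The sum over good squares is thus at most $C\Theta$. Each circle about $x$ with radius in $[|x|-1/2,|x|]$ meets $B(0,1)$. By the maximum principle, the oscillations of $v$ on the doubled squares that it meets sum to at least $\Theta$. Integrating over the radius and using \eqref{eq:badsum} gives $\Theta\le CR\sqrt\Theta$. So $F$ is locally bounded, and by disjointness of the $U_S$ so is $\sum_{\rm good}(\osc_{2S}F)^2$.

\emph{Equicontinuity.} The oscillation of $F$ on $B(x,\rho)$ is at most the corresponding sum along any circle about $x$ of radius $t\in[\rho,1]$. Integrating against $dt/t$ gives $\osc_{B(x,\rho)}F\le C|\log\rho|^{-1/2}+o(1)$. So a subsequence has a continuous nonconstant limit.

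\emph{Identification.} For a test function $\psi$, cancellation along the edges gives
\[
\int F\,\db\psi=\sum_S\Big(\int_SF\,\db\psi-\frac1{2i}\oint_{\partial S}F\psi\,dz\Big).
\]
Each term vanishes for holomorphic $F$. It is therefore $O(\delta_1|a_S||S|^2)$ for good $S$ and $O(|S|\osc_{2S}F)$ for bad $S$. The sum tends to zero, so the limit is entire. If the limit took a value twice, then by \eqref{eq:bdry} the images of two distant small balls would eventually both contain that value. This contradicts (i) and the injectivity of $f$. So the limit is affine.
\end{proof}

\subsection{Maps between circle packings}

Let $P,P'$ be packings of the same piece of triangulation. Cut each triangle into six right triangles, each spanned by a disk center, a tangency point and the incenter. The \emph{packing map} $g$ from $P$ to $P'$ is affine on each right triangle. Write $|Dg-c|=|\partial g-c|+|\db g|$.

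\begin{lemma}\label{lem:pack}
Suppose the triangles of $P$ cover $B(0,100)$, the disks of these triangles have radii at most $\ell^{-50}$, and $|g(x)-x|\le1$ on $B(0,100)$. Then $|Dg|\le C$ on $B(0,50)$, and for large $n$ and all $c\in\bbC$,
\[
\int_{B(0,5)}|\db g|\le\ell^{-40}\int_{B(0,10)}|Dg-c|+n^{-2}.
\]
\end{lemma}

\begin{proof}
We first recall the discrete Schwarz lemma \cite{BS,HeS}. Let $V$ be the set of vertices whose $P$-disks lie in $\bbD$. Suppose they are interior, and that their $P'$-disks and those of their neighbors lie in $\bbD$. Then on $V$ the hyperbolic radii in $P'$ are at most those in $P$. If not, shrink $P'$ about $0$ until the inequality first holds, with equality at some $v$. Center both disks of $v$ at $0$ by automorphisms of $\bbD$. Every neighbor then has signed curvature in $P$ at most that in $P'$, strictly so if it is not in $V$. The angles at $v$ decrease with these curvatures and sum to $2\pi$ in both packings. So all neighbors lie in $V$ and satisfy equality. Repeating this contradicts the finiteness of $V$.

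Apply this to the balls of radii $10$ and $20$ about corresponding centers, and then with the roles exchanged. We get $r_v'\asymp r_v$ for the radii in $B(0,60)$. The inradius $r_f$ of a triangle satisfies $r_f^{-2}=\sum_{i<j}(r_ir_j)^{-1}$, so $r_f'\asymp r_f$ as well.

Call the disk centers and incenters \emph{nodes}, and set $u_x=\log(r_x'/r_x)$. Two incident nodes $x\sim y$ span a kite of area $r_xr_y$, on which $g$ has singular values $e^{u_x}$ and $e^{u_y}$. This proves the first claim.

At each node both packings satisfy $\sum_{y\sim x}\arctan(r_y/r_x)=\pi$, the equation of an orthogonal circle pattern (see \cite{BoS}). Subtracting gives
\[
\sum_{y\sim x}c_{xy}(u_y-u_x)=0,\qquad
c_{xy}=\int_0^1\frac{dt}{2\cosh(\log(r_y/r_x)+t(u_y-u_x))}\asymp\frac{r_xr_y}{|x-y|^2}.
\]
The $c_{xy}$ are symmetric. Testing against $\psi^2(u-a)$, for a cutoff $\psi$ and a constant $a$, gives
\[
\sum c_{xy}(\psi_x^2+\psi_y^2)(u_x-u_y)^2\le C\sum c_{xy}\big((u_x-a)^2+(u_y-a)^2\big)(\psi_x-\psi_y)^2 .
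\]
Let $a$ be $\log|c|$, truncated to a fixed interval containing the range of $u$. On a kite, $|u_x-a|+|u_y-a|\le C|Dg-c|$ and $|\db g|\le C|u_x-u_y|$. With $B_t=B(0,t)$ and $5\le t\le 9$ we obtain
\[
\|\db g\|_{L^2(B_t)}\le C\ell^{-49}\|Dg-c\|_{L^2(B_{t+1/\ell})}.
\]
On $B_{t+2/\ell}$, write $g$ as a holomorphic function plus the Cauchy transform of $\db g$. The Beurling transform is an isometry of $L^2$, so
\[
\|Dg-c\|_{L^2(B_{t+1/\ell})}\le C\ell^2\big(\|\db g\|_{L^2(B_{t+2/\ell})}+\|Dg-c\|_{L^1(B_{10})}\big).
\]
Iterate these two inequalities $\lfloor\ell\rfloor$ times.
\end{proof}

\section{Local perturbations of the Brownian motion}\label{sec:local}

In Section~\ref{sec:def} we define the perturbations and state the two main estimates. Section~\ref{sec:coup} constructs the couplings we need, and Section~\ref{sec:flat} proves flatness. Sections~\ref{sec:sparse} and~\ref{sec:canc} treat sparse changes and cancellation. They are combined in Section~\ref{sec:ind}.

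\subsection{The definition of the perturbations}\label{sec:def}

Take a Poisson process of rate $1/m$ on $\bbR$, independent of $Z$. The \emph{blue times} $b_i$ are its points that have no other point in the preceding $m$ units of time. The blocks are the intervals $[b_i,b_{i+1}]$. Their lengths are at least $m$, and w.o.p.\ at most $m\ell^2$. Each blue time is independently \emph{marked} with probability $q$, and $D$ is the set of marked times.

The \emph{environment} $\omega$ consists of $h$, $h^{\rm IG}$ and the image under $\eta$ of the Poisson points with their marks. Given the fields, this image is a Poisson process of intensity $\mu/m$. In a fine ball, the blocks are determined locally by $\omega$.

Choose a \emph{red time} $\tau_i$ uniformly in the middle third of each block. Let $[t]$ be the largest even integer at most $t$. For $y\in\bbR^2$, let $[y]$ be the nearest point of the even sublattice of $\mathbb Z^2$. For a continuous path $y$ we define two random paths.
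\begin{itemize}
\item $\mathsf B(y)$: join the points $(\tau_i,y_{\tau_i})$ by independent Brownian bridges, keep the values at the blue times, and join these by new Brownian bridges.
\item $\mathsf W(y)$: join the points $([b_i],[y_{b_i}])$ by independent simple random walk bridges, keep the values at the times $[\tau_i]$, and join these by new walk bridges.
\end{itemize}
The walk bridges exist w.o.p., and otherwise we use any convention. Note that $\mathsf B(Z)$ has the increments of a Brownian motion.

A \emph{local perturbation} is $X=\mathsf B(Z+u)$ or $X=\mathsf W(Z+u)$. The \emph{offset} $u\in\bbR^2$ may be any random variable, and the construction is carried out conditionally on $(\omega,u)$. On each block, $X$ depends on conditionally independent variables attached to boundedly many adjacent blocks. W.o.p.\ $|X-Z-u|\le w/10$.

A \emph{modification} of $X$ is any path of the same type which stays within $w$ of $Z+u$ and equals $X$ except within two blocks of $D$.

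The exponent $\beta$ in \eqref{eq:heur} solves $6\beta+4\beta^2=2$. Define $W$ by
\begin{equation}\label{eq:W}
W(z,r)^2=q^2+r^{-4}\sum_{t=r,\,r/2,\,r/4,\ldots}\ \int_{B(z,10r)}t^2\big(1\wedge \cN(x,t)^{-2\beta}\big)\,dx .
\end{equation}

\begin{proposition}\label{prop:flat}
For every $\delta>0$ the following holds w.o.p. If $B(z,r)$ is admissible and $\cN(z,r)\ge H^2$, then every chart over $B(z,\ell r)$ of every modification of $X$ is $\delta$-flat at $(z,r)$.
\end{proposition}

\begin{proposition}\label{prop:excess}
For every $\e>0$ the following holds w.o.p. If in addition $\cN(z,r)\ge H^8$, then every such chart satisfies $\ex_1(F;z,r/2)\le n^\e W(z,r)$.
\end{proposition}

\subsection{Couplings}\label{sec:coup}

For a walk $x$, define a continuous path $\mathsf S(x)$ as follows. Join the points $([\tau_i],x_{[\tau_i]})$ by walk bridges. Take the value at $[b_i]$, replace it by a uniform point of its Voronoi cell in the even sublattice, and place it at time $b_i$. Join these points by Brownian bridges.

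Let $\cZ$ be a simple random walk. The intermediate walk in the definition of $\mathsf S(\cZ)$ is again a simple random walk, and the two walks are exchangeable. Consequently, modulo a common lattice translation,
\begin{equation}\label{eq:rev}
\text{given the blue times and $Y'=\mathsf S(\cZ)$, the walk $\cZ$ has the law of $\mathsf W(Y')$.}
\end{equation}

\begin{lemma}\label{lem:smooth}
Let $y$ be a continuous path with $|y_t-y_s|\le\ell(1+|t-s|)^{1/2}$, and let $x$ be a walk with $|x-y|\le\ell^4$. One can couple $Y=\mathsf B(y)$, $Y'=\mathsf S(x)$ and two Bernoulli$(q/2)$ sets $D_0,D_0'$ of blue times with these properties. The set $D_0$ is independent of $Y$ and the times, and $D_0'$ is independent of $Y'$ and the times. W.o.p.\ $Y=Y'$ at every blue time outside $D_0\cap D_0'$, and on every block between two such times.
\end{lemma}

\begin{proof}
Given the times, the values $Y_{b_i}$ are independent Gaussians with variances between $cm$ and $m\ell^2$. The values $Y'_{b_i}$ are also independent. By the local central limit theorem, the ratio of the two densities is $1+O(\ell^7m^{-1/2})$ within distance $\ell^2\sqrt m$ of the mean. Couple them maximally, independently for each $i$. Given either value, if it lies in this range, the two differ with probability at most $q/2$. So the set of disagreements can be enlarged to each of the required Bernoulli sets. Use the same standard bridges between blue times.
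\end{proof}

\begin{lemma}\label{lem:walk}
A simple random walk $\cZ$ and $Y'=\mathsf S(\cZ)$ can be coupled with a Brownian motion $\wt Y$ with an offset, a set $\wt D$ of marks, and a local perturbation $\wt X=\mathsf W(\wt Y)$, so that w.o.p.\ $\cZ$ is a modification of $\wt X$. Moreover there is a Bernoulli$(q/2)$ set $D'$, independent of $(\cZ,Y')$ and the times, such that w.o.p.\ $\wt Y=Y'$ on all blocks with no endpoint in $D'$.
\end{lemma}

\begin{proof}
Couple a Brownian motion and a walk by \cite{KMT}, applied to the two independent diagonal coordinates. Apply Lemma~\ref{lem:smooth} to this pair, and call the outputs $\wt Y,Y',\wt D,D'$. Enlarge $\wt D$ independently to have parameter $q$. Now discard the original pair and the red times. Given the rest, sample $\cZ=\mathsf W(Y')$ and $\wt X=\mathsf W(\wt Y)$ with the same new red times, using the same bridges wherever the endpoints agree. By \eqref{eq:rev}, $(\cZ,Y')$ has the right law.
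\end{proof}

Because of the rounding, $\mathsf W(Z+u)$ depends on the position of the graph of $Z+u$ relative to the lattice. This position is not a local function of the environment. The next lemma shows that its effect is sparse.

Suppose two environments agree on a ball $B$, after a similarity. Say that two paths \emph{agree off $D^*$} if their surfaces are isomorphic over every fine ball $B'$ with $2B'\subset\frac12B\setminus\eta(D^*)$. The isomorphisms must be compatible with each other and match corresponding tiles, up to two steps at the ends of blocks.

\begin{lemma}\label{lem:local}
A modification of $X$ agrees with $X$ off $D$. If two environments agree on a ball $B$ which is fine for both, then their local perturbations $X,X'$, with any offsets, can be coupled with a Bernoulli$(q)$ set $D^*$ so that they agree off $D^*$, provided both stay within $w$ of their Brownian motions. The coupling involves only variables of blocks contained in $B$.
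\end{lemma}

\begin{proof}
By (M2), the blocks meeting $\frac34B$ correspond in the two environments. On each of them the graph of $Z'+u'$ is that of $Z+u$ translated by a vector $v=(v^0,v^1,v^2)$, which is the same for consecutive blocks. If $d^j_Z(s,t)\le\ell w$, the tree path from $\eta(s)$ to $\eta(t)$ lies in $B$. So the corresponding times $s',t'$ come in the same order and are at the same $d^j$-distance, and $v^j$ is the same at $s$ and $t$. The same is true with the environments exchanged.

For $\mathsf B$ use the same variables, so that the graph of $X'$ is that of $X$ translated by $v$. For $\mathsf W$ round each coordinate of $v$ down to an even integer, obtaining $\hat v$. By the local central limit theorem, the law of a retained point $([\tau_i'],X'_{[\tau_i']})$ is within total variation distance $q$ of the $\hat v$-translate of the corresponding law for $X$. Couple these points maximally and independently, and use the same bridges where possible. The failures lie in a Bernoulli$(q)$ set $D^*$. Away from it, the graph of $X'$ is that of $X$ translated by $\hat v$. For a modification the same holds off $D$, with translation zero.

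It remains to compare the gluings over $B'$. Let $s<t$ with $d_X^j(s,t)=0$. Then $d_Z^j(s,t)\le4w$, so $s'<t'$ and $X'^j_{s'}=X'^j_{t'}$. Suppose $X'^j_{\sigma'}<X'^j_{s'}$ for some $\sigma'\in[s',t']$. Then $d^j_{Z'}(s',\sigma')\le Cw$. So $\sigma'$ corresponds to a time $\sigma\in[s,t]$, in an unchanged block, with the same $v^j$. This gives $X^j_\sigma<X^j_s$, a contradiction. Hence $d^j_{X'}(s',t')=0$, and the converse is symmetric.

For walks, these relations determine the triangulation and all the collapsing over $B'$. For Brownian paths they give a homeomorphism which is conformal inside each tile, and hence conformal by (M3).
\end{proof}

We will use the lemma in several disjoint balls $B_i$ at once. Suppose that each $\omega_i'$, with its offset, is sampled from a law depending only on $\omega|_{B_i}$, and agrees with $\omega$ on $B_i$. The couplings involve disjoint sets of variables, so we can arrange that
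\begin{equation}\label{eq:resample}
\text{given $\omega$, the $(\omega_i',X_i',D_i^*)$ are independent, and the $i$th law depends only on $\omega|_{B_i}$.}
\end{equation}
In a ball that is not fine we simply sample the triple independently of $X$.

\subsection{Flatness}\label{sec:flat}

Suppose $\cN(z,r)\ge H^7$. Cover $B(z,\sqrt\ell\,r)$ by dyadic squares with side in $(r/4,r/2]$, and subdivide each until $\cN(S)\le H^5$. We call the resulting squares \emph{stopped}. By Lemma~\ref{lem:basic} and \eqref{eq:tiny}, their sides lie between a power of $n$ and $r/L$. They and their ancestors have $\cN\ge H^4$. By \eqref{eq:W}, those meeting $B(z,9r)$ satisfy
\begin{equation}\label{eq:stopped}
r^{-3}\sum|S|^3\le Cr^{-2}\Big(\sum|S|^4\Big)^{1/2}\le n^{o(1)}W(z,r).
\end{equation}

\begin{proof}[Proof of Proposition~\ref{prop:flat}]
By a net argument it suffices to treat one ball. We may also assume $\cN(z,r)\le H^7$, since the other case then follows from Lemma~\ref{lem:flat} applied to the stopped squares, all of which are good.

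Let $\delta_1$ be given by Lemma~\ref{lem:flat}. Tile $B(z,2r/\delta_1)$ by squares of side $t=r\ell^{-10}$. For a large constant $K$, call $S$ good if $B_S=B(c_S,4Kt)$ misses $\eta(D)$ and every chart of $X$ over $B(c_S,Kt)$ is $\delta_1$-flat at $S$. By Lemma~\ref{lem:local}, the same then holds for all modifications. We claim that there is an event $\cG$ of overwhelming probability such that, for each $p>0$, large $n$ and distinct squares,
\begin{equation}\label{eq:peierls}
\bbP\big[\cG,\ H^2\le\cN(z,r)\le H^7,\ S_1,\dots,S_k\text{ are bad}\big]\le p^k .
\end{equation}

Consider a reference model in which $n^A$ in \eqref{eq:window} is replaced by $N\in[mH,mH^8]$, and $B_0=B(1/4,1/20)$ plays the role of $B_S$. With probability $1-o(1)$, the ball $B_0$ is fine and is visited within a stretch of $m^{1/4}$ blocks. With probability $1-o(1)$ a Bernoulli$(q)$ set misses this stretch. In the walk case take the offset from Lemma~\ref{lem:walk}, so that the perturbation coincides there with a simple random walk.

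Since $w=o(\sqrt N)$, Theorem~\ref{thm:HY} and the remarks after it give, with probability $1-o(1)$, a chart over $B_0$ within $o(1)$ of the identity. Every other chart differs from it by a univalent map or a packing map. By Koebe's theorem or Theorem~\ref{thm:HeS}, if $K$ is large, the central square is good with probability $1-o(1)$, even with $\delta_1/2$ and $K/2$ in the flatness condition. This is uniform in $N$.

To prove \eqref{eq:peierls}, pass to a fixed fraction of the squares so that the balls $4B_{S_i}$ are disjoint, and condition on the environment outside these balls. Let $O_i$ be the oscillation of the harmonic parts on $2B_{S_i}$. The variable $(\sum O_i^2)^{1/2}$ has mean $O(\sqrt k)$. It is $O(1)$-Lipschitz for the Dirichlet norm, because harmonic extension decreases energy. By Gaussian concentration, at least half of the $O_i$ are at most $K_1$, except with probability $e^{-cK_1^2k}$, for any large constant $K_1$.

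For such an $i$, map $B_{S_i}$ to $B_0$ and take $N=m\cN(c_{S_i},16Kt)$. The conditional law of the environment on this ball is absolutely continuous with respect to the reference law, with uniformly integrable density. Extend it to a reference configuration by the conditional law, and couple as in \eqref{eq:resample}. On $\cG$, the square can be bad only if one of the reference events above fails. These failures are conditionally independent and have conditional probability $o(1)$. Taking $K_1$ large proves \eqref{eq:peierls}.

Group the bad squares into clusters according to the components of $\bigcup5S$. There are $J=O((r/t)^2)$ squares, and at most $C^j$ possible clusters of size $j$ through each. By \eqref{eq:peierls}, there are $k$ clusters of size $j$ with probability at most $\binom Jk(Cp)^{jk}$ on $\cG$. So w.o.p.\ all clusters have size at most $\ell^2$, and at most $(Cp)^jJ+\ell^2$ have size $j$. Surround each cluster by a curve just outside its component. The sum in condition (iv) of Lemma~\ref{lem:flat}, before rescaling by $r$, is at most
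\[
Ct^2\sum_{j\le\ell^2}j^3\big((Cp)^jJ+\ell^2\big)\le\delta_1r^2
\]
for small $p$. That lemma finishes the proof.
\end{proof}

We may let $\delta\to0$ slowly with $n$, and from now on \emph{flat} means $o(1)$-flat. Slopes at overlapping flat balls of comparable size have ratio $1+o(1)$. Hence slopes change by a factor $(r/t)^{o(1)}$ between scales $r$ and $t\le r/2$.

\subsection{Sparse changes}\label{sec:sparse}

\begin{lemma}\label{lem:sparse}
Let $B(z,r)$ be admissible. Let $X'$ be a modification of $X$, or let $X,X'$ be coupled as in Lemma~\ref{lem:local} on $B(z,100r)$, with Proposition~\ref{prop:flat} holding for both. W.o.p.\ the following is true if $\cN(z,r)\ge H^7$. Rescale so that $(z,r)=(0,1)$, and let $F,F'$ be normalized charts of $X,X'$ over $B(0,\ell)$, both $\vartheta$-flat at $(0,1)$. Then there is a holomorphic $G$ on $B(0,3)$ with
\[
\int_{B(0,1)}|F'-G\circ F|\le\cE,\qquad \sup_{B(0,3)}|G-\mathrm{id}|\le C\vartheta+\cE,\qquad\text{where }\cE=n^{o(1)}W(z,r).
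\]
\end{lemma}

\begin{proof}
The factor $n^{o(1)}$ in $\cE$ may change from line to line. Let $D^*$ be the Bernoulli set off which the paths agree. Consider the stopped squares meeting $B(0,9)$. Call $S$ \emph{clean} if $B(c_S,2000|S|)$ misses $\eta(D^*)$.

\emph{Step 1: the area of the other squares.} Fix a side $t$. Split the dyadic squares of that side into boundedly many classes with disjoint balls $B(c_S,4000t)$. Given the field outside the balls of one class, the numbers of selected Poisson points in the half-balls are independent. For a square that can be stopped, the conditional mean is at most $qH^6$ by Lemma~\ref{lem:basic}(i). By a Chernoff bound, w.o.p.\ at most $H^7(1+q/t^2)$ stopped squares of side $t$ are not clean. Summing over the sides that occur and using \eqref{eq:stopped},
\begin{equation}\label{eq:holes}
\sum_{S\text{ not clean}}|S|^2\le n^{o(1)}\big(q+\max|S|^2\big)\le\cE .
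\end{equation}

\emph{Step 2: the transition map.} Both charts are flat at the stopped squares and their ancestors, with slopes $n^{o(1)}$. So they distort distances from $c_S$ that exceed $|S|$ by at most a factor $n^{o(1)}$. The balls $B_S=B(b_S,2|a_S||S|)$, defined from $F$, cover $B(0,6)$ and have radii at most $L^{-1/2}$. Those that are not clean have total area at most $\cE$.

For clean $S$, let $g$ be the conformal map or packing map from the first chart to the second on $100B_S$. Lemma~\ref{lem:pack} applies after rescaling by the two slopes. Its hypothesis on radii follows from flatness at scale $\ell^{-60}|S|$. Its conclusions are immediate in the conformal cases. Thus $|Dg|\le n^{o(1)}$ on $50B_S$.

It follows that $g$ is $n^{o(1)}$-Lipschitz on the union of the clean balls $10B_S$. Indeed, two points either lie in a common ball $50B_S$, or are far apart compared with both of their balls, and then the distortion bound applies. Extend $g$ to a $K$-Lipschitz map of the plane, with $K=n^{o(1)}$.

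\emph{Step 3: the integral of $|\db g|$.} Let $I(t)=\int_{B(0,t)}|\db g|$ for $4\le t\le5$. Put $t'=t+1/\ell$ and $G_t=g-\cC(\mathbf 1_{B(0,t')}\db g)$. This function is holomorphic on $B(0,t')$, and $|G_t''|\le CK\ell^2$ on $B(0,t+1/2\ell)$. Choose disjoint clean balls meeting $B(0,t)$ whose $5$-fold dilates cover all such balls. Apply Lemma~\ref{lem:pack} to each with $c=G_t'(b_S)$. With $\mathcal M$ the Hardy--Littlewood maximal operator, \eqref{eq:stopped} and \eqref{eq:holes} give
\[
I(t)\le\cE+C\ell^{-40}\int_{B(0,6)}\mathcal M\big(\mathbf 1_{B(0,t')}|Dg-G_t'|\big).
\]
For $p=1+1/\ell$, both $\mathcal M$ and the Beurling transform have norm $O(\ell)$ on $L^p$. Also $\|\db g\|_{L^p(B(0,t'))}\le CI(t')+n^{-1}$, since $|\db g|\le n$. As $n^{-1}\le q$, we get $I(t)\le\cE+e^{-2}I(t+1/\ell)$. Iteration gives $I(4)\le\cE$. So $G=g-\cC(\mathbf 1_{B(0,4)}\db g)$ satisfies
\[
\|g-G\|_{L^1(B(0,4))}\le\cE,\qquad |G|+|G'|\le n^{o(1)}\text{ on }B(0,3).
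\]

\emph{Step 4: conclusion.} For clean $S$ meeting $B(0,1)$, the supremum of $|F'-G\circ F|$ on $S$ is at most $n^{o(1)}|S|$ plus the average of $|g-G|$ on $U_S=B(b_S,|a_S||S|/8)$. These disks are disjoint. On the other squares the supremum is at most $n^{o(1)}$. Summing with \eqref{eq:stopped} and \eqref{eq:holes} gives the first estimate. On clean balls $|g-\mathrm{id}|\le C\vartheta+n^{o(1)}|S|$. Hence $\|G-\mathrm{id}\|_{L^1(B(0,4))}\le C\vartheta+\cE$, which gives the second.
\end{proof}

\subsection{Cancellation}\label{sec:canc}

Let $B(z_0,R)$ be admissible and $r=R/L$. For $z\in B(z_0,4R)$ put
\[
\overline W(z)^2=W(z,r)^2+\max_{r\le t\le R/2}(t/r)^2\big(1\wedge\cN(z,t)^{-2\beta}\big).
\]
By \eqref{eq:W} and Lemma~\ref{lem:basic}(i), w.o.p.
\begin{equation}\label{eq:Wbar}
\text{the average of $\overline W^2$ over $B(z_0,4R)$ is at most $\Lambda^CL^2W(z_0,R)^2$.}
\end{equation}
The same holds for averages over grids of mesh $O(r)$.

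Suppose $B(z,20r)\subset B(y,t/2)$ and $t\le R/2$. For $x\in B(z,10r)$ and $t'\le r$, given $\cF_{y,t}$, the variable $h_{t'}(x)$ is Gaussian with variance $\log(t/t')+O(1)$. Since $6\beta+4\beta^2=2$, the conditional mean of $t'^2\cN(x,t')^{-2\beta}$ is at most $\Lambda t^2\cN(z,t)^{-2\beta}$. Summing over $t'$, and using the trivial bound $t'^2$ at very small scales, we get w.o.p.
\begin{equation}\label{eq:condW}
\bbE[W(z,r)^2\mid\cF_{y,t}]\le\Lambda^C\,\overline W(z)^2 .
\end{equation}

\begin{lemma}\label{lem:canc}
Let $z$ range over a $1000r$-separated subset of $B(z_0,4R)$. Let $\zeta_z$ be conditionally independent given $\omega$. Suppose the conditional law of $\zeta_z$ depends only on $\omega|_{B(z,100r)}$, and becomes that of $-\zeta_z$ when $\omega$ is rotated about $z$ by a quarter turn. Suppose $|\zeta_z|\le\kappa+\lambda W(z,r)$ for deterministic $\kappa,\lambda\ge0$. Then for deterministic weights $a_z$, w.o.p.
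\[
\Big|\sum_za_z\zeta_z\Big|^2\le\Lambda^C\sum_z|a_z|^2\big(\kappa+\lambda\overline W(z)\big)^2 .
\]
\end{lemma}

\begin{proof}
Realize $\zeta_z$ as a function of $\omega|_{B(z,100r)}$ and an independent variable located at $z$. Include in $\cF_{y,t}$ these variables and the Poisson points outside $B(y,t)$. The mean of $\zeta_z$ vanishes under any rotation invariant law. By Lemma~\ref{lem:rot} and Cauchy--Schwarz, w.o.p.
\begin{equation}\label{eq:mean}
|\bbE[\zeta_z\mid\cF_{z,t}]|\le\ell^3(r/t)\,\bbE[|\zeta_z|^2\mid\cF_{z,t}]^{1/2}.
\end{equation}
For $t<\ell^2r$ this is trivial.

Let $t_k=2^k\cdot100r$, up to a last scale of about $R/100$. Write $\zeta_z$ as the sum of the last conditional expectation and the differences
\[
\zeta_z^{(0)}=\zeta_z-\bbE[\zeta_z\mid\cF_{z,t_0}],\qquad
\zeta_z^{(k)}=\bbE[\zeta_z\mid\cF_{z,t_{k-1}}]-\bbE[\zeta_z\mid\cF_{z,t_k}].
\]
There are $O(L^2)$ points, so \eqref{eq:mean}, \eqref{eq:condW} and Cauchy--Schwarz bound the sum of the last conditional expectations.

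By the Markov property, $\zeta_z^{(k)}$ is determined by the data in $B(z,2t_k)$, and it is centered given $\cF_{z,t_k}$. Group the points by squares $S$ of side $t_k$. Split the squares into boundedly many classes with disjoint balls $B(c_S,10t_k)$. Within a class, the sums $Y_S=\sum_{z\in S}a_z\zeta_z^{(k)}$ are independent and centered given the outside of these balls.

Each $Y_S$ has $O((t_k/r)^2)$ terms, and this number cancels the factor $(r/t_k)^2$ from \eqref{eq:mean}. So by \eqref{eq:condW}, w.o.p.\ both $|Y_S|^2$ and its conditional mean are at most $\Lambda^C\sum_{z\in S}|a_z|^2(\kappa+\lambda\overline W(z))^2$. The exceptional event in \eqref{eq:mean} contributes negligibly, since $q\le W\le C$. Finally, a real martingale $Y$ satisfies $\bbP[|Y|\ge x,\ [Y]+\langle Y\rangle\le y]\le2e^{-x^2/2y}$ \cite[Theorem 2.1]{BT}. Apply this with dyadic $y$ and $x=\ell\sqrt y$, and sum over the classes and over $k$.
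\end{proof}

\subsection{Induction over scales}\label{sec:ind}

\begin{lemma}\label{lem:step}
Let $B(z_0,R)$ be admissible, $r=R/L$, $N_0\ge H^7$ and $\vartheta=o(1)$. Suppose that for each $z\in B(z_0,4R)$ and each choice of offset, the following holds with probability at least $1-p$. If $\cN(z,r)\ge N_0$, then every chart of $X$ over $B(z,R)$ is $\vartheta$-flat at $(z,r)$ and has $\ex_1(F;z,r)\le\kappa+\lambda W(z,r)$.

Then the following holds with probability at least $1-L^Cp-p_n$, where $p_n$ is a fixed superpolynomially small sequence. If $\cN(z_0,R)\ge HN_0$, every chart of $X$ over $B(z_0,\ell R)$ satisfies
\begin{equation}\label{eq:step1}
\ex_1(F;z_0,R)\le L^{o(1)}(1+L\vartheta)\big(\kappa/L+\lambda W(z_0,R)\big)+n^{o(1)}W(z_0,R).
\end{equation}
If $\lambda=0$ and the hypothesis holds for $\ex_\infty$, then also
\begin{equation}\label{eq:step2}
\ex_\infty(F;z_0,R)\le(L^{-1+o(1)}+C\vartheta)\kappa+n^{o(1)}\max_{z\in B(z_0,4R)}W(z,r).
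\end{equation}
\end{lemma}

\begin{proof}
Rescale so that $(z_0,R)=(0,1)$, and normalize $F$. Let $\psi_r$ be a smooth radial probability density supported in $B(0,r/4)$. Put
\[
\wt F=F*\psi_r,\qquad \nu=\db\wt F/\partial\wt F,\qquad e(z)=\ex_1(F;z,r)\le C\vartheta .
\]
Convolution with $\psi_r$ fixes holomorphic functions. Hence $|\nu|+r|\nabla\nu|\le Ce(z)$ on $B(z,r/4)$. Since the slopes at scale $r$ are $L^{o(1)}$, we also have $\|F-\wt F\|_1\le L^{-1+o(1)}\|e\|_1$, and similarly in $L^\infty$ with $\ex_\infty$. Norms of $e$ are averages over a grid $\Gamma$ of mesh $r/L$ in $B(0,4)$.

\emph{Step 1: linearization.} The map $\wt F$ is bounded and has small Beltrami coefficient, so $\|\partial\wt F\|_{L^4(B(0,3))}\le C$. The function $G=\wt F-\cC(\mathbf 1_{B(0,3)}\db\wt F)$ is bounded and holomorphic on $B(0,3)$, and $\|\partial\wt F-G'\|_4\le C\vartheta$ there. Let $\psi$ be a cutoff supported in $B(0,2)$ and equal to one on $B(0,1)$. Then
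\[
\wt F-G'\,\cC(\psi\nu)-\cC\big(\psi\nu(\partial\wt F-G')\big)
\]
is holomorphic on $B(0,1)$. The last term is $O(\vartheta\|e\|_2)$ in $L^1$ and $O(\vartheta\|e\|_\infty)$ in $L^\infty$. It remains to bound $\cC(\psi\nu)$.

\emph{Step 2: a local version of $\nu$.} Fix $z\in\Gamma$. Rotate $\omega|_{B(z,100r)}$ about $z$ by $j$ quarter turns, with $j$ uniform in $\{0,1,2,3\}$. Extend it to an environment $\omega'$ using the conditional law of the outside given the inside. Let $X'$ be its perturbation with offset zero. By Lemma~\ref{lem:rot}, the law of $\omega'$ is at most $4$ times that of $\omega$, up to a superpolynomially small error. So the hypothesis and all earlier estimates hold for $X'$ as well.

Choose a chart $F'$ of $X'$ over $B(z,1)$ measurably, and let $\nu'$ be its coefficient. Set $\zeta_z=(-1)^j\nu'(z)$ if this is at most $C(\kappa+\lambda W(z,r))$ in modulus, and $\zeta_z=0$ otherwise. Split $\Gamma$ into $O(L^2)$ subgrids of mesh between $1000r$ and $2000r$. On each subgrid, couple as in \eqref{eq:resample}. Since $W(z,r)$ is local and rotation invariant, the $\zeta_z$ satisfy the hypotheses of Lemma~\ref{lem:canc}. We claim that
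\begin{equation}\label{eq:nuzeta}
|\nu(z)-\zeta_z|\le C\vartheta e(z)+n^{o(1)}W(z,r).
\end{equation}

A quarter turn changes the sign of a Beltrami coefficient, so we may rotate back and assume $j=0$. Rescale $B(z,r)$ to the unit ball and normalize both charts there. We may assume that $\cE$ in Lemma~\ref{lem:sparse} is small. That lemma gives $F'=G_1\circ F$ up to $\cE$ in $L^1$, with $G_1'=1+O(\vartheta+\cE)$. Write $F=G_0+E$ with $G_0$ holomorphic and $\|E\|_1\le Ce(z)$. On $B(0,1/2)$,
\[
G_1\circ F=G_1\circ G_0+E+O\big((\vartheta+\cE)|E|\big).
\]
So the numerators of $\nu(z)$ and $\nu'(z)$ differ by $O(\vartheta e(z)+\cE)$. The denominators are $1+O(\vartheta)$. This proves \eqref{eq:nuzeta}.

\emph{Step 3: summation.} Let $k(x)$ equal $1/\pi x$ for $|x|\ge r$ and $\bar x/\pi r^2$ otherwise. Replace the Cauchy kernel by $k$, the integral by a Riemann sum over $\Gamma$, and $x$ by a nearest point of $\Gamma$. This changes $\cC(\psi\nu)(x)$ by $O(\|e\|_1/L)$ in $L^1$ and by $O(\|e\|_\infty/L)$ in $L^\infty$. What is left is an average over the subgrids of sums $\sum_za_z(x)\nu(z)$, with $|a_z(x)|\le Cr^2|k(x-z)|$. We have
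\[
\sum_z|a_z(x)|\le C,\qquad \sum_z|a_z(x)|^2\le Cr^2\ell,\qquad\int_{B(0,1)}|a_z(x)|^2dx\le Cr^4\ell .
\]
Replace $\nu(z)$ by $\zeta_z$ using \eqref{eq:nuzeta}, and apply Lemma~\ref{lem:canc}. The sums of the $\zeta_z$ contribute at most $\Lambda^CL^{-1}(\kappa+\lambda\|\overline W\|_2)$ in $L^1$, and at most $\Lambda^C\kappa/L$ in $L^\infty$ if $\lambda=0$. Now \eqref{eq:Wbar} gives \eqref{eq:step1} and \eqref{eq:step2}. We used the hypothesis at $L^{O(1)}$ points.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:excess}]
We apply Lemma~\ref{lem:step} a total of $O(\ell/\log L)$ times. The failure probability is multiplied by $n^{O(1)}$, so all conclusions hold w.o.p.

\emph{Improving flatness.} Suppose $\cN(z,r)\ge n^\e$. For every $a$ there is $c>0$ such that, outside an event of probability $n^{-a}$, we have $\cN(x,t)\ge n^{\e/2}$ for $x\in B(z,10r)$ and $rn^{-c}\le t\le r$. Then $W(z,r)$ is polynomially small. So for such balls the last term of \eqref{eq:step2} is w.o.p.\ at most $L^{-10}$.

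Suppose $\ex_\infty\le\delta_k$ for all balls with $\cN\ge n^\e H^{2k}$ and all charts over their $\ell$-fold dilates. This holds with $\delta_0=o(1)$ by Proposition~\ref{prop:flat}. Apply it at scale $r/\theta$, where $\theta=\max(\delta_k^{1/2},\ell/L)$, and linearize the holomorphic approximation. This shows that charts over $B(z,Lr)$ are $\vartheta$-flat at $(z,r)$, with $\vartheta=C(\theta+\delta_k/\theta)\le C\theta$. By \eqref{eq:step2} we may take
\[
\delta_{k+1}=C\delta_k^{3/2}+L^{-1/2}\delta_k+L^{-10}.
\]
After $O(\log\ell)$ steps $\delta_k\le L^{-2}$, while $H^{2k}=n^{o(1)}$. So the flatness hypothesis of Lemma~\ref{lem:step} holds with $\vartheta=C\ell/L$ and $N_0=n^{2\e}$.

\emph{The sharp bound.} Given a radius, write it as $L^jr_0$ with $n\le L^j<nL$. We show by induction on $k\le j$ that balls of radius $L^kr_0$ with $\cN\ge H^7$ satisfy
\[
\ex_1\le\lambda_k(L^{-k}+W),\qquad \lambda_0=n^{\e}.
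\]
By flatness $\ex_1\le1$. So the bound is trivial for $k=0$. It is also trivial when $\cN\le n^{3\e}$, since then $W\ge n^{-\e}$. For the other balls, \eqref{eq:step1} gives it with $\lambda_{k+1}=L^{o(1)}\lambda_k+n^{o(1)}$. Hence $\lambda_j\le n^{\e+o(1)}$, and $L^{-j}\le q\le W$.

This proves the estimate for $X$ on $B(z,r)$. For a modification, apply Lemma~\ref{lem:sparse} and compose the two holomorphic functions on $B(z,2r/3)$. A net argument gives all balls at once, and $\e$ was arbitrary.
\end{proof}

\section{The rate of convergence for tree-weighted maps}\label{sec:rate}

In Section~\ref{sec:iid} we pass from local perturbations to arbitrary strong couplings. In Section~\ref{sec:global} we prove Theorem~\ref{thm:main}, and in Section~\ref{sec:exist} we prove Theorem~\ref{thm:rate}.

\subsection{The i.i.d.\ walk case}\label{sec:iid}

In the next statement each step of the walk is its own block.

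\begin{proposition}\label{prop:iid}
Fix $\e>0$, $A_0\ge1$ and $A>A_0+2$. For each $m$ there are a set $\cG$ of Brownian paths and a set $\cG'$ of two-sided walks, each of probability at least $1-n^{-10}$, with the following property. Let $Z\in\cG$ and $\cZ\in\cG'$ satisfy $|Z-\cZ|\le\ell^4$. Suppose
\[
B(z,Lr)\subset\eta([-n^{A_0},n^{A_0}])\setminus\{0\},\qquad\cN(z,r)\ge H^9 .
\]
Then every chart $F$ of $\cZ$ over $B(z,\ell^5r)$ is $\e$-flat at $(z,r)$, and $\ex_1(F;z,r)\le n^\e W(z,5r)$.
\end{proposition}

\begin{proof}
Call a local perturbation \emph{regular} if the conclusions of Lemmas~\ref{lem:basic} and~\ref{lem:fine} and of Propositions~\ref{prop:flat} and~\ref{prop:excess} hold, together with the event in \eqref{eq:tiny} for a large $A'$. We also require $\eta([-2n^{A_0},2n^{A_0}])\subset\frac12\bbD$, which holds w.o.p.\ by Lemma~\ref{lem:basic}(ii), (iii) and the choice of $A$.

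Let $\cG$ consist of those $Z$ that satisfy the modulus bound of Lemma~\ref{lem:smooth}, and given which $\mathsf B(Z)$ is regular with probability at least $9/10$. Let $\cG'$ consist of those $\cZ$ given which, with probability at least $9/10$, the conclusions of Lemma~\ref{lem:walk} hold and $\wt X$ is regular. Markov's inequality gives the stated probabilities.

Fix $Z$ and $\cZ$ as in the statement. Sample $Y=\mathsf B(Z)$, $Y'=\mathsf S(\cZ)$ and $D_0$ by Lemma~\ref{lem:smooth}. Given $\cZ$, $Y'$ and the times, sample $\wt Y,\wt D,\wt X,D'$ from their conditional law in Lemma~\ref{lem:walk}. The set $D'$ is independent of everything sampled before it. So $D_0\cup D'$ can be enlarged to a Bernoulli$(q)$ set $D$ independent of $Y$ and the times, which we use as the marks for $Y$. With positive probability:
\begin{itemize}
\item $\wt Y$ is a modification of the regular perturbation $Y$ of $Z$;
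\item $\cZ$ is a modification of the regular perturbation $\wt X$ of $\wt Y$.
\end{itemize}
Fix such an outcome. The rest of the proof is deterministic.

The embedding of the surface of $\wt Y$ is a chart $F_1$ relative to $Z$. It is flat at $(z,t)$ for $r\le t\le\ell^5r$, and at the stopped squares of $B(z,5r)$ and their ancestors. By \eqref{eq:adj}, \eqref{eq:bdry} and \eqref{eq:tiny}, the balls corresponding to $B(z,5r)$ and to these squares are admissible for $\wt Y$.

Let $(x,t)$ be one of these scales, with slope $a$. The chart $F_1$ is flat near $x$ down to scale $t\ell^{-10}$. So each ball of radius $|a|t\ell^{-3}$ near $F_1(x)$ contains the image of a ball of radius $t\ell^{-4}$. Both curves are parameterized by area, so Lemma~\ref{lem:basic}(ii) gives
\begin{equation}\label{eq:transfer}
\wt\cN(F_1(x),|a|t)\ge\Lambda^{-C}\cN(x,t),
\end{equation}
where tildes refer to $\wt Y$. Change coordinates on both sides so that $(z,r)=(0,1)$ and $F_1$ is normalized. We claim that $\wt W(0,4)\le n^{o(1)}W(0,5)$. Indeed, split the integral in \eqref{eq:W} over the sets $F_1(S)$. Use \eqref{eq:transfer} for scales above $|a_S||S|$ and \eqref{eq:stopped} for smaller scales.

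The given embedding of $\cZ$ is also a chart $F_2$ relative to $\wt Y$, and $F(x)\subset F_2(F_1(x))$. Both factors are flat, so $F$ is flat. Proposition~\ref{prop:excess} gives holomorphic $G_1,G_2$ on $B(0,2)$, close to the identity on compact subsets, with $\|F_i-G_i\|_1\le n^{o(1)}W(0,5)$. By \eqref{eq:transfer}, $F_2$ is flat on the image of each stopped square. As in Step 4 of Lemma~\ref{lem:sparse},
\[
\int_{B(0,1)}|F-G_2\circ G_1|\le n^{o(1)}\Big(\|F_2-G_2\|_1+\sum|S|^3\Big)+C\|F_1-G_1\|_1\le n^{o(1)}W(0,5).\qedhere
\]
\end{proof}

\subsection{The whole-plane and sphere topology cases}\label{sec:global}

We return to the surface $(h,\eta)$ of Theorem~\ref{thm:main}, on which a step has area $1/n$. A M\"obius map independent of $n$ does not affect that theorem. So we use the circle average embedding of the cone, and an embedding of the sphere with its root at $\infty$ and a second quantum typical point at $0$.

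In both cases the lateral part of $h$ is that of a whole-plane GFF \cite{DMS}. For the sphere this is true under the infinite measure, and almost sure properties that are invariant under adding constants pass to the unit area sphere. In cylinder coordinates the radial part has asymptotic slopes of modulus $Q-\gamma<Q$. So we can couple $h$ with a whole-plane GFF $h^0$ such that $h-h^0$ is continuous off $\{0,\infty\}$ and
\begin{equation}\label{eq:minor}
h\ge h^0-2Q\log_+|\cdot|-C
\end{equation}
for a random $C$. Write $\langle z\rangle=1+|z|$ and
\[
N(z,r)=n\big(r/\langle z\rangle^2\big)^{1/\alpha}.
\]
Let $\mu_*(x,t)$ be the least mass of a ball of radius $t\ell^{-4}$ in $B(x,t)$. The next lemma collects standard multifractal estimates in the form we need.

\begin{lemma}\label{lem:multi}
Almost surely, for every $\e>0$ and all large $n$, the following hold.
\begin{enumerate}[(i)]
\item For $|z|\le n$ and $n^{-2}\le t\le r\le\langle z\rangle/10$,
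\[
n\mu_*(z,r)\ge n^{-\e}N(z,r),\qquad
r^{-4}\int_{B(z,r)}t^2\big(n\mu_*(x,t)\big)^{-2\beta}dx\le n^\e N(z,r)^{-2\beta}.
\]
\item Every segment of $\eta$ of duration $1/n$ has spherical diameter at most $n^{-\alpha+\e}$.
\item For fixed $a>0$, some ball of radius $n^{-a}$ in $B(0,2)$ has mass at most $n^{-a/\alpha+\e}$.
\end{enumerate}
\end{lemma}

\begin{proof}
The law of the measure of $h^0-2Q\log_+|\cdot|$ is invariant under $z\mapsto1/z$. So by \eqref{eq:minor} it suffices to prove (i) for $h^0$ and $|z|\le2$, with $t$ at least any fixed power of $n$. As in Lemma~\ref{lem:basic}(ii), $\mu_*(x,t)\ge n^{-o(1)}t^3e^{\gamma h_t^0(x)}$. A union bound gives $h^0_t(x)\ge2\log t-o(\ell)$. Since $3+2\gamma=1/\alpha$, the first estimate follows.

Let $\theta=2\beta\gamma$, so that $2-6\beta=\theta^2/2$. The second integral is at most $n^{-2\beta+o(1)}I$, where
\[
I=\int_{B(z,r)}t^{\theta^2/2}e^{-\theta h_t^0(x)}dx .
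\]
For $1<p<4/\theta^2$ we have $\bbE[I^p]\le Cr^{(2+\theta^2/2)p-\theta^2p^2/2}$, uniformly in $t\le r$ \cite[Section 2]{RV}. Take $p=2/\theta$, and sum over dyadic $t\le r$ and $O(r^{-2})$ centers. The Borel--Cantelli lemma gives, with a random constant,
\[
I\le Ct^{-\e}r^{2+\theta^2/2-2\theta}=Ct^{-\e}r^{4-2\beta/\alpha}.
\]
This proves (i), since $\e$ is arbitrary.

By scale invariance, Lemma~\ref{lem:basic}(iii) holds in $B(0,n)$. With (i) it gives (ii). For (iii), given $b<2$, there is a point $x$ with $1<|x|<2$ and $h^0_t(x)/\log t\to b$ \cite{HMP}. Apply the upper bound of Lemma~\ref{lem:basic}(ii) at $x$, with $b$ close to $2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Fix a small $\e>0$ and work on $\cK_n$.

\emph{Step 1: reduction to two-sided paths.} In the whole-plane topology put $\wh Z_t=\sqrt nZ_{t/n}$ and $\wh\cZ=\cZ^n$. For $A_0$ large, almost surely $B(0,n)\subset\eta([-n^{A_0-1},n^{A_0-1}])$ for large $n$, by \cite[Lemmas 2.9 and 2.12]{HY}.

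In the sphere topology, let $\wh\cZ$ extend $\cZ^n$ by independent steps. Let $\wh Z$ have the increments of $\sqrt nZ_{\cdot/n}$ on $[1,n-1]$, and independent Brownian increments elsewhere, strongly coupled with the new steps. The law of $\wh\cZ$ has density $O(n^3)$ with respect to simple random walk \cite[Lemma 2.15]{HY}. By the entrance law of the excursion, $\wh Z$ has density $O(n^3)$ with respect to Brownian motion. The interior of $\eta([1/n,1-1/n])$ contains $B(0,n^{\alpha-\e})$ by Lemma~\ref{lem:multi}(ii). By (M3) it is conformally equivalent to the corresponding part of the surface of $\wh Z$.

In both cases $|\wh Z-\wh\cZ|\le\ell^4$ in our time range. By the Borel--Cantelli lemma, for large $n$ Proposition~\ref{prop:iid} applies to this pair for all dyadic $m\in[n^\e,n]$.

\emph{Step 2: the embedding is a chart.} By (M1), Lemma~\ref{lem:basic}(iv) and Lemma~\ref{lem:multi}(ii), triangles over $B(0,n)$ that share a vertex lie over points at spherical distance at most $n^{-\alpha+o(1)}$. Likewise the image of a cone excursion has a boundary of spherical diameter at most $n^{-\alpha+o(1)}$, so one side of it is that small.

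On the sphere the small side has $o(n)$ triangles, so it is the collapsed side. In the plane, the collapsed side can be the large one only if it contains $B(0,n^{\alpha-\e})$. Almost surely this ball has mass at least $n^c$ for large $n$. A cone excursion of length at least $n^{1+c}$ contains time zero with probability at most $C\sum_{k\ge n^{1+c}}k\cdot k^{-3}$, which is summable in $n$. So all collapsed regions are small.

On the sphere, place $\infty$ at the first triangle (in an adjacent interstice, for the packing). In both topologies the embedding now defines a function $F$ on $B(0,n^{\alpha-\e})$ as in Section~\ref{sec:charts}, and it is a chart over the balls used below.

\emph{Step 3: local estimates.} Let
\begin{equation}\label{eq:range}
|z|\le n^{\alpha-2\e},\qquad n^{\e-\alpha}\langle z\rangle^2\le r\le n^{-\e}|z| .
\end{equation}
Put $N=N(z,r)\ge n^{\e/\alpha}$, and choose a dyadic $m\asymp N^{2\alpha}$. By Koebe's theorem, the conformal map to the surface of $\wh Z$ is nearly affine on $B(z,L^2r)$. Lemma~\ref{lem:basic}(ii) and Lemma~\ref{lem:multi}(i) show that the image ball, and any fixed dilate of it, has $\cN\ge n^{-o(1)}N/m\ge H^9$ and
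\[
W\le n^{o(1)}\big(m^{-1/2}+(N/m)^{-\beta}\big)\le n^{o(1)}N^{-\alpha}.
\]
The last inequality is \eqref{eq:num}. By Proposition~\ref{prop:iid}, $F$ is flat at $(z,r)$ and
\begin{equation}\label{eq:disp}
r\ex_1(F;z,r)\le n^{-\alpha+o(1)}\langle z\rangle^2 .
\end{equation}

Next, $F$ is flat at every $(z,r)$ with $|z|\le n^{\alpha-5\e}$ and $n^{4\e-\alpha}\langle z\rangle^2\le r\le n^{\alpha-5\e}$. To see this, apply Lemma~\ref{lem:flat} with squares of side $u=n^{\e-\alpha}(\langle z\rangle+\ell r)^2=O(n^{-3\e}r)$. Only the $O(n^{2\e})$ squares nearest the origin can fail \eqref{eq:range}. The sum in condition (iv) is $O(n^{5\e}u^2)=o(r^2)$. Normalize $F$ at $(0,1)$. Then the slopes at all these balls are $n^{o(1)}$.

\emph{Step 4: summation over scales.} Put $R=n^{\alpha-6\e}$, and write $\rho$ for a quantity at most $n^{-\alpha+C\e}$. Let $F_r=F*\psi_r$. In the range \eqref{eq:range}, the estimate \eqref{eq:disp} gives
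\[
|F_r-F_{r/2}|+r|\db F_r|\le\rho\langle z\rangle^2 .
\]
At the scale $r=n^{4\e-\alpha}\langle z\rangle^2$, flatness gives $|F-F_r|\le\rho\langle z\rangle^2$. Summing over $O(\ell)$ scales, the same bound holds with $r\asymp n^{-\e}|z|$, for $1/R\le|z|\le2R$. On $B(0,2/R)$ the oscillation of $F$ is at most $\rho$, by flatness.

Glue these functions $F_r$, and a constant near $0$, by a partition of unity on dyadic annuli. We obtain a smooth $\wh F$ on a neighborhood of $\overline{B(0,R)}$ with
\[
|F-\wh F|\le\rho\langle z\rangle^2,\qquad|\db\wh F|\le\rho\,\frac{\langle z\rangle^2}{|z|}\,\mathbf 1_{|z|\ge1/R}.
\]
Let $G$ be the affine map that agrees with $\wh F$ at $0$ and $1$. Its coefficients are within $o(1)$ of those of the identity. The Cauchy--Pompeiu formula gives
\[
\wh F(z)-G(z)=\frac1{2\pi i}\oint_{|y|=R}\wh F(y)k(z,y)\,dy-\frac1\pi\int_{B(0,R)}\db\wh F(y)k(z,y)\,d^2y,
\]
where $k(z,y)=\frac{z(z-1)}{y(y-1)(y-z)}$. Let $|z|\le R/2$. Since $|\wh F|\le n^{o(1)}R$, the first term is at most $n^{o(1)}\langle z\rangle^2/R$. The second is at most $C\ell\rho\langle z\rangle^2$. Hence $G^{-1}\circ F$ is within spherical distance $n^{-\alpha+C\e}$ of the identity on $B(0,R/2)$.

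By \eqref{eq:bdry}, the image of $B(0,R/4)$ covers the sphere except for a neighborhood of $\infty$ of radius $n^{-\alpha+C\e}$. By injectivity, all faces not over $B(0,R/2)$ lie in such a neighborhood. Finally, each disk over $B(0,R/2)$ lies in the union of the triangles at its center. So $\Delta_n\le n^{-\alpha+C\e}$ for this normalization. A normalization that minimizes $\Delta_n$ up to a factor two works for all $\e$. This proves assertion 1.

\emph{Step 5: lower bounds.} By Lemma~\ref{lem:multi}(iii), some ball of radius $n^{-\alpha-\e/2}$ in $B(0,2)$ has mass less than $1/n$. The segment $\eta([(k-1)/n,k/n])$ through its center must leave it. All points of this segment are within $\Delta_n$ of any one point of $\Phi(k)$. So $\Delta_n\ge n^{-\alpha-\e}$, for every coupling and normalization.

Clearly $\mathrm{mesh}_n\le2\Delta_n$. For the lower bound, take a ball of radius $r=n^{-\alpha+2\e}$ and mass at most $n^{-1+C\e}$. By assertion 1, if $\Phi(k)$ meets the half-ball, then the $k$th segment of $\eta$ lies in the ball. So the half-ball is covered by at most $n^{C\e}$ of the sets $\Phi(k)$. One of them, and hence one disk or face, has diameter at least $rn^{-C\e}$. This proves assertion 2.

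\emph{Step 6: the measures.} Split $nJ$ into intervals of $m\asymp n^{2\alpha}$ steps. W.o.p., also on the sphere, each contains $m/4+O(\ell\sqrt m)$ steps of each kind. So the two measures assign to these intervals masses whose discrepancies sum to $O(\ell n^{-\alpha})$. By Lemma~\ref{lem:basic}(iii), at most $n^{2\alpha+o(1)}$ of the corresponding segments of $\eta$ have diameter above $n^{-\alpha}$. Their total mass is $n^{4\alpha-1+o(1)}\le n^{-\alpha}$, since $5\alpha<1$. The remaining mass is moved by at most $n^{-\alpha}+\Delta_n$. This proves assertion 3.
\end{proof}

\subsection{Existence of strong couplings}\label{sec:exist}

\begin{proof}[Proof of Theorem~\ref{thm:rate}]
We couple each $\cZ^n$ with $Z$, and take the walks conditionally independent given $Z$. In the whole-plane topology, \cite{KMT} gives couplings for which $\cK_n$ holds w.o.p. The claim follows from the Borel--Cantelli lemma and Theorem~\ref{thm:main}.

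On the sphere it suffices to find couplings with $\bbP[\cK_n]\to1$. Let $s=2\lfloor\ell^3\rfloor$, and let $p_k$ be the transition function of the walk killed on leaving the quadrant. Let $x,y$ be even lattice points with $x/\sqrt s$ and $y/\sqrt s$ in a compact subset of the open quadrant. The reflection principle and Stirling's formula give, uniformly,
\[
p_s(0,x)\sim\frac{32x^1x^2}{\pi s^3}e^{-|x|^2/s},\qquad
p_{n-2s}(x,y)\sim\frac{32x^1x^2y^1y^2}{\pi n^3},\qquad
p_n(0,0)\sim\frac{32}{\pi n^3},
\]
where superscripts on $x,y$ denote coordinates. So the four coordinates of $(\cZ^n_s,\cZ^n_{n-s})/\sqrt s$ converge to independent variables with density $4\pi^{-1/2}u^2e^{-u^2}$ on $(0,\infty)$. The excursion $\sqrt nZ_{\cdot/n}$ has the same limit. Couple the two pairs of endpoints within $o(\sqrt s)$ in probability.

Given the endpoints, first couple the unconditioned bridges of duration $n-2s$. By the strong coupling of bridges \cite[Section 6]{LT}, applied to the diagonal coordinates, their distance exceeds that of the endpoints by at most $C\ell=o(\sqrt s)$, except with probability $n^{-10}$. The Brownian bridge stays in the quadrant with probability
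\[
\prod_{j=1,2}\big(1-e^{-4x^jy^j/(n-2s)}\big)\ge n^{-2}.
\]
Translating the quadrant by $o(\sqrt s)$ changes this probability by a factor $1+o(1)$. So the two events of staying in the quadrant have a symmetric difference that is negligible compared with either. Hence the conditioned bridges can be coupled within $o(\sqrt s)$ with probability $1-o(1)$.

On $[0,s]$ and $[n-s,n]$ both paths are $O(\sqrt s)$ in probability. Since $\sqrt s=o(\ell^2)$, we conclude that $\bbP[\cK_n]\to1$.
\end{proof}

\end{document}
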